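\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{Extended states for Dirac operators of random magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main_thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques*}{Question}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sg}{\mathrm{s}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
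\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Herm}{Herm}

\begin{document}

\begin{abstract}
Let $B$ be an ergodic random magnetic field on $\R^3$ with non-zero mean. We prove that almost surely the absolutely continuous spectrum of its Dirac operator is $\R$, and that of its Pauli operator is $[0,\infty)$, however strong the disorder is. The statement for the Dirac operator survives the addition of an ergodic matrix potential. If the law of that potential is quasi-invariant under local changes, the spectrum is purely absolutely continuous.
\end{abstract}

\maketitle

%%%%%%%%
\section{Introduction}

\subsection{Spectral flow and extended states}
A magnetic field $B=\curl A$ on $\R^3$ and a Hermitian $2\times2$ matrix potential $W$ determine the Dirac (or Weyl) operator
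\[ H=\sigma\cdot(-i\nabla-A)+W \]
on $L^2(\R^3;\C^2)$, where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. When $W=0$, its square is the Pauli operator $(-i\nabla-A)^2-\sigma\cdot B$. A vector in the absolutely continuous subspace of either operator is called an \emph{extended state}.

On a closed $3$-manifold the spectrum is discrete, and one counts the eigenvalues that cross zero as $A$ varies. Taubes \cite{Taubes} found the leading term of this count for $A=ra$ and $r\to\infty$. Tsai \cite{Tsai} reduced the error to $\mathcal{O}(r)$ when $a$ is the contact form of an open book whose monodromy consists of disjoint Dehn twists. His idea is that the low modes run along the field in one direction only, and are almost holomorphic on the surfaces transverse to it. Their net number is thus a Riemann--Roch number of these surfaces. It can be read off from a symmetric model, and then carried to the given manifold by comparing dimensions in short windows.

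One-way motion has a different meaning on an open space. Consider $-i\frac{\dd}{\dd x}+v(x)$. On a circle, adding a constant to $v$ moves all its eigenvalues the same way. On the line, it is gauge equivalent to $-i\frac{\dd}{\dd x}$, so that every state is extended no matter how disordered $v$ is. For finitely many channels this phenomenon is explained by the following theorem of Asch, Bourget and Joye.

\begin{thm}[\cite{ABJ}]\label{thm_ABJ}
Let $U$ be a unitary operator and $P$ an orthogonal projection. If $U^*PU-P$ is of trace class and has non-zero trace, the absolutely continuous spectrum of $U$ is the whole circle.
\end{thm}

Bols and Werner \cite{BW} deduced from it that the edge spectrum of a two-dimensional Hall insulator has an absolutely continuous part filling the bulk gap. Earlier results on edges, such as \cite{FGW}, used positive commutators and weak disorder.

\subsection{Disorder in all three directions}
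Theorem \ref{thm_ABJ} says nothing about a random field that fills $\R^3$. The cross section is now a plane, and the trace class hypothesis fails. In such situations a non-zero index is known to be incompatible with the usual localization bounds \cite{GKS,PS}. That conclusion does not exclude purely singular spectrum. Absolutely continuous spectrum has been obtained by other means on trees \cite{Klein} and for decaying potentials \cite{Denisov}.

\begin{ques*}
Do the Dirac and Pauli operators of a stationary random magnetic field on $\R^3$ have extended states?
\end{ques*}

This is the magnetic counterpart of the extended states problem for the Anderson model \cite[problem 1]{Simon21}. We answer it whenever the mean field is not zero.

\begin{main_thm}[Theorem \ref{thm_main} and corollary \ref{cor_Pauli}]
Let $(B,W)$ be an ergodic pair of continuous random fields on $\R^3$ whose suprema over the unit ball have finite fourth moments. Suppose that $\dv B=0$ and that $\bar B=\E B(0)\neq0$. Then the following hold almost surely.
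\begin{enumerate}
\item The absolutely continuous spectrum of $H$ is $\R$. The density of extended states per unit volume is at least $|\bar B|/4\pi^2$ at almost every energy.
\item The absolutely continuous spectrum of the Pauli operator of $B$ is $[0,\infty)$.
\item If the law of $(B,W)$ is quasi-invariant under smooth, compactly supported changes of $W$, then $H$ has no singular spectrum.
\end{enumerate}
\end{main_thm}

Neither smallness nor independence is assumed, and the constant in (1) is attained by the constant field. Part (3) applies, for example, as soon as $W$ contains an independent Gaussian summand of the kind described in section \ref{subsec_fields}, however weak. To our knowledge, extended states were not previously known for these operators at arbitrary strength of three-dimensional stationary disorder.

The theorem has limits. It does not cover $\bar B=0$, and it has no bearing on scalar Schr\"odinger operators. For the Pauli operator we exclude embedded singular spectrum only at low energy and moderate disorder (proposition \ref{prop_window}).

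The proof shares with Tsai's count the picture of low modes running one way along the field. Let the mean field point along the $x_3$-axis. Adding $\kappa\sigma_3$ to $H$ would move an eigenvalue with speed $\langle\psi,\sigma_3\psi\rangle$, and $\sigma_3=i[H,x_3]$ is also the velocity along the field. Hence the \emph{current} per unit volume takes the place of the spectral flow. It has two properties:
\begin{enumerate}
\item at every energy it is the Riemann--Roch number per unit area of a transverse plane, divided by $2\pi$;
\item a subspace of dimension $n$ per unit area, lying in an energy window of length $\delta$, carries a current of at most $n\delta/2$.
\end{enumerate}
Cut an energy interval into windows of length $\delta$. We show that the singular states that meet a fixed slab are approximated by subspaces of the windows whose dimensions per unit area add up to $o(1/\delta)$. By the second property they carry no current. By the first, extended states must exist.

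Several ingredients come from elsewhere. In physics the first property is the chiral anomaly \cite{NN}. Approximating a singular subspace window by window goes back to Carey and Pincus \cite{CP} and Voiculescu \cite{Voi}. Here the windows are selected at random, separately at each site, and dimension is measured per unit area. A related result is the Kato--Rosenblum theorem for semifinite von Neumann algebras \cite{LSSW}, which we do not use. Part (3) is in the spirit of Jak\v{s}i\'c and Last \cite{JL} and of the Fermi golden rule \cite{AHS}.

Here is the plan of the paper.

Section \ref{sec_prel} defines the operators, the traces and the current, and states the theorem precisely. Section \ref{sec_est} proves a local trace bound and the bound on the current in a window.

Section \ref{sec_model} solves the constant field by separation of variables. In section \ref{sec_current} we show that a random field has the same current as its mean.

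Section \ref{sec_lower} contains the dimension count and the lower bound on the extended states. The last section removes the singular spectrum.

%%%%%%%%
\section{Preliminary}\label{sec_prel}

\subsection{Random fields}\label{subsec_fields}
Fix a standard probability space $(\Omega,\PP)$ with a measurable, measure preserving and ergodic action $(T_y)_{y\in\R^3}$. Write $\Herm$ for the Hermitian $2\times2$ matrices.

\begin{defn}
A pair of random variables $B:\Omega\to\R^3$ and $W:\Omega\to\Herm$ is \emph{admissible} if
\begin{itemize}
\item $B_\omega(x)=B(T_x\omega)$ and $W_\omega(x)=W(T_x\omega)$ are continuous in $x$;
\item $\dv B_\omega=0$ as a distribution;
\item $M=1+\sup_{|x|\leq4}\big(|B_\omega(x)|+|W_\omega(x)|\big)$ satisfies $\E M^4<\infty$.
\end{itemize}
It is \emph{quasi-invariant} if, for every $w\in\mathcal{C}^\infty_c(\R^3;\Herm)$, the laws of $(B_\omega,W_\omega+w)$ and $(B_\omega,W_\omega)$ have the same null sets.
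\end{defn}

A basic example is
\[ B(x)=\bar B+\sum_{j\in\Z^3}\curl\big(u(x-j)\,\xi_j\big)~, \]
where $u\in\mathcal{C}^1_c(\R^3)$ and the $\xi_j\in\R^3$ are independent and identically distributed with finite fourth moment. It becomes admissible after a uniformly distributed shift, which does not affect the spectrum.

To obtain a quasi-invariant pair from any admissible one, add to each of the four real components of $W$ an independent stationary Gaussian field with spectral density $\epsilon(1+|k|^2)^{-3}$, where $\epsilon>0$. Such a field is continuous and mixing, its local suprema have all moments, and its Cameron--Martin space is the Sobolev space $H^3(\R^3)$.

A rotation of $\R^3$ acts on $\sigma$ by a unitary conjugation. We may therefore assume that $\E B=(0,0,b)$ with $b\geq0$.

\subsection{The Dirac operator}

\subsubsection{Self-adjointness}
The potential $A(x)=\int_0^1 sB(sx)\times x\,\dd s$ is continuous and has curl $B$. Write
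\[ H=D+V~,\qquad D=-i\sigma\cdot\nabla~,\qquad V=W-\sigma\cdot A~. \]
This operator is essentially self-adjoint on $\mathcal{C}^\infty_c$. Indeed, an $L^2$ solution of $H\psi=\pm i\psi$ lies in $H^1_{\rm loc}$. It obeys $\|\chi\psi\|\leq\|\nabla\chi\|_\infty\|\psi\|$ for every cut-off function $\chi$, and so it vanishes. The domain of $H$ therefore consists of all $\psi\in L^2$ with $H\psi\in L^2$. A bounded Lipschitz function $h$ preserves the domain, and
\begin{equation}\label{eqn_comm}
i[H,h]=\sigma\cdot\nabla h~.
\end{equation}
Let $P^{\ac}$ and $P^{\sg}=1-P^{\ac}$ be the projections onto the absolutely continuous and the singular subspaces of $H$. They depend measurably on $\omega$, as do all bounded Borel functions of $H_\omega$; see \cite[chapter V]{CL}.

\subsubsection{Translations}
The field $A_\omega(\cdot+y)-A_{T_y\omega}$ is continuous and curl free. It is the gradient of a $\mathcal{C}^1$ function $\theta$ with $\theta(0)=0$. The unitary operator $(U_{y,\omega}\psi)(x)=e^{-i\theta(x)}\psi(x+y)$ satisfies
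\[ U_{y,\omega}H_\omega U_{y,\omega}^*=H_{T_y\omega}~, \]
and $U_{y',T_y\omega}U_{y,\omega}$ equals $U_{y+y',\omega}$ up to a constant phase.

\subsection{Trace per unit volume and per unit area}
Regard $\Z^2$ as $\Z^2\times\{0\}\subset\Z^3$, and put
\[ C_3=\Lambda=[0,1)^3~,\qquad C_2=[0,1)^2\times\R~. \]
For $d=2,3$, let $\cM_d$ be the von Neumann algebra of measurable, essentially bounded families $X=(X_\omega)$ with $U_{\gamma,\omega}X_\omega U^*_{\gamma,\omega}=X_{T_\gamma\omega}$ for all $\gamma\in\Z^d$. For $X\geq0$ set
\[ \tau_d(X)=\E\tr(\one_{C_d}X\one_{C_d})~. \]
Let $\fS_p$ denote the Schatten classes. For any $X\in\cM_d$, translation invariance gives
\[ \tau_d(XX^*)=\sum_\gamma\E\|\one_{C_d}X\one_{C_d+\gamma}\|^2_{\fS_2}=\sum_\gamma\E\|\one_{C_d-\gamma}X\one_{C_d}\|^2_{\fS_2}=\tau_d(X^*X)~. \]
Thus $\tau_d$ is the usual faithful, normal, semifinite trace. We use its cyclicity and H\"older's inequality for the norms $\|X\|_p=\tau_d(|X|^p)^{1/p}$; see \cite{FK}.

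The trace of a projection in $\cM_2$ is a dimension per unit area. It cannot increase under a linear map. Precisely, let $X\in\cM_2$, let $Q\in\cM_2$ be a projection, and let $K$ project onto the closure of $\ran(XQ)$. The partial isometry $v$ in the polar decomposition of $XQ$ has $vv^*=K$ and $v^*v\leq Q$. Hence
\begin{equation}\label{eqn_dim}
\tau_2(K)\leq\tau_2(Q)~.
\end{equation}

\begin{defn}
For a bounded Borel set $S\subset\R$, the \emph{density of states} and the \emph{current} are
\[ \cN(S)=\tau_3(\one_S(H))~,\qquad \cJ(S)=\tau_3(\sigma_3\one_S(H))~. \]
Replacing $\one_S(H)$ by $\one_S(H)P^{\ac}$ defines $\cN^{\ac}$ and $\cJ^{\ac}$. Replacing it by $\one_S(H)P^{\sg}$ defines $\cJ^{\sg}$.
\end{defn}

Lemma \ref{lem_trace} shows that these numbers are finite. Since $\|\sigma_3\|=1$, we have $|\cJ|\leq\cN$ and $|\cJ^{\ac}|\leq\cN^{\ac}$.

\subsection{The estimate on extended states}
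Write $|S|$ for Lebesgue measure.

\begin{thm}\label{thm_main}
Let $(B,W)$ be admissible, with $\E B=(0,0,b)$ and $b>0$.
\begin{enumerate}
\item For every bounded Borel set $S$,
\[ \cN^{\ac}(S)\geq\cJ^{\ac}(S)=\frac{b}{4\pi^2}|S|~. \]
\item Almost surely, $\one_S(H)P^{\ac}\neq0$ for every Borel set $S$ with $|S|>0$.
\item If the pair is quasi-invariant, then $P^{\sg}=0$ almost surely.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor_Pauli}
Suppose in addition that $W=0$. Almost surely, the Pauli operator $H^2$ has absolutely continuous spectrum $[0,\infty)$. For $m>0$, the massive Dirac operator $\left[\begin{smallmatrix} m&H\\ H&-m\end{smallmatrix}\right]$ has absolutely continuous spectrum $\R\setminus(-m,m)$.
\end{cor}

\begin{proof}
Diagonalizing the $2\times2$ matrix by functions of $H$ turns the massive operator into $\sqrt{H^2+m^2}\oplus(-\sqrt{H^2+m^2})$. The maps $E\mapsto E^2$ and $E\mapsto\sqrt{E^2+m^2}$ preserve null sets under both images and preimages. Both claims now follow from (2).
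\end{proof}

\begin{rem*}
The letter $c$ stands for a constant whose value may change from line to line. It never depends on $\omega$, except in section \ref{sec_pure}, where the field is fixed.
\end{rem*}

%%%%%%%%
\section{Some estimates}\label{sec_est}
The first lemma is deterministic.

\begin{lem}\label{lem_trace}
Let $B$ and $W$ be continuous, with $\dv B=0$.
\begin{enumerate}
\item There is an absolute constant $c$ such that $\tr\big(\one_\Lambda(H^2+1)^{-2}\one_\Lambda\big)\leq cM^4$.
\item If such pairs $(B_n,W_n)$ converge to $(B,W)$ locally uniformly, then $\one_\Lambda f(H_n)\one_\Lambda\to\one_\Lambda f(H)\one_\Lambda$ in $\fS_1$ for every $f\in\mathcal{C}_c(\R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix smooth functions $\chi_1,\chi_2,\chi_3$ supported in $\{|x|<4\}$, with $\chi_1=1$ on $\Lambda$ and $\chi_{j+1}=1$ on the support of $\chi_j$. Put $R=(H-i)^{-1}$. Applying $D-i$ to $\chi_2R$ gives
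\begin{equation}\label{eqn_R1}
\chi_2R=\chi_3(D-i)^{-1}\big\{\chi_2+([D,\chi_2]-V\chi_2)R\big\}~.
\end{equation}
Since $(1+|k|)^{-1}\in L^4(\R^3)$, the operator $\chi_3(D-i)^{-1}$ lies in $\fS_4$ by \cite[theorem 4.1]{SimonTI}. The braces have norm at most $cM$, so $\|\chi_2R\|_{\fS_4}\leq cM$. Next, $\chi_1R=R\chi_1+R[D,\chi_1]R$ gives
\begin{equation}\label{eqn_R2}
\one_\Lambda R^2=\one_\Lambda(\chi_2R)\big\{\chi_1(\chi_2R)+[D,\chi_1](\chi_2R)R\big\}~.
\end{equation}
Hence $\|\one_\Lambda R^2\|_{\fS_2}\leq cM^2$, which is (1).

In (2), $V_n\to V$ locally uniformly and $\mathcal{C}^\infty_c$ is a common core. Therefore $g(H_n)\to g(H)$ strongly for every bounded continuous $g$. Recall that $XY_n\to XY$ in $\fS_p$ if $X\in\fS_p$ and $Y_n^*\to Y^*$ strongly. By \eqref{eqn_R1}, $\chi_2R_n\to\chi_2R$ in $\fS_4$. By \eqref{eqn_R2}, $\one_\Lambda R_n^2\to\one_\Lambda R^2$ in $\fS_2$. To finish, write
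\[ \one_\Lambda f(H_n)\one_\Lambda=(\one_\Lambda R_n^2)\,g(H_n)\,(\one_\Lambda R_n^2)^*~,\qquad g(E)=(E^2+1)^2f(E)~. \qedhere\]
\end{proof}

In particular $(E^2+1)^{-2}\dd\cN(E)$ is a finite measure. Vitali's convergence theorem gives the following consequence.

\begin{cor}\label{cor_cont}
Suppose that admissible pairs $(B_n,W_n)$ converge to an admissible pair $(B,W)$ locally uniformly, almost surely, and that the variables $M_n^4$ are uniformly integrable. Then $\int f\,\dd\cJ_n\to\int f\,\dd\cJ$ for every $f\in\mathcal{C}_c(\R)$.
\end{cor}

The next estimate bounds the current by a dimension.

\begin{prop}\label{prop_window_current}
Let $I$ be an interval of length $\delta$. If $K\in\cM_2$ is a projection with $K\leq\one_I(H)$ and $\tau_2(K)<\infty$, then
\[ \big|\E\tr(\sigma_3\one_\Lambda K\one_\Lambda)\big|\leq\frac{\delta}{2}\,\tau_2(K)~. \]
\end{prop}

\begin{proof}
Let $F$ be the indicator function of the slab $\{0\leq x_3<1\}$, and let $h=\min\{\max\{x_3,0\},1\}-\frac12$. If $E_0$ is the midpoint of $I$, then \eqref{eqn_comm} gives
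\[ K\sigma_3FK=iK[H-E_0,h]K~. \]
Since $\|(H-E_0)K\|\leq\delta/2$ and $|h|\leq1/2$, this operator has norm at most $\delta/2$. Finally $\one_{C_2}F=\one_\Lambda$, so cyclicity gives
\[ \E\tr(\sigma_3\one_\Lambda K\one_\Lambda)=\tau_2(\sigma_3FKF)=\tau_2(K\sigma_3FK)~. \qedhere\]
\end{proof}

%%%%%%%%
\section{The model case: a constant field}\label{sec_model}
Let $H_0$ be the operator with $B=(0,0,b)$, $b>0$, and $W=0$. We separate variables as Tsai does on the product of a page and a circle \cite[section 4.4]{Tsai}.

\subsection{The current}
Put $\zeta=x_1+ix_2$, and consider the Cauchy--Riemann operator $\fd=-2i(\partial_{\bar\zeta}+\frac b4\zeta)$ on the plane. After a Fourier transform in $x_3$, with dual variable $k$, the operator $H_0$ becomes
\begin{equation}\label{eqn_model}
\begin{bmatrix}k&\fd^*\\ \fd&-k\end{bmatrix}~,\qquad\text{where}\quad \fd\fd^*=\fd^*\fd+2b~.
\end{equation}
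The eigenspaces of $\fd^*\fd$ are the Landau levels $L_n$, $n\geq0$, with eigenvalues $2bn$. The kernel of the projection onto each $L_n$ equals $b/2\pi$ on the diagonal. The space $L_0=\ker\fd$ consists of the square integrable functions $g(\zeta)e^{-b|\zeta|^2/4}$ with $g$ holomorphic, while $\ker\fd^*=0$. Thus $b/2\pi$ is the Riemann--Roch number per unit area.

\begin{prop}\label{prop_model}
The current of $H_0$ is $\frac{b}{4\pi^2}\dd E$. On $|E|<\sqrt{2b}$ it equals the density of states.
\end{prop}

\begin{proof}
On $L_0\oplus0$ the operator \eqref{eqn_model} is the scalar $k$. For $n\geq1$, it preserves $L_n\oplus L_{n-1}$ and acts there as the matrix with diagonal entries $k,-k$ and off-diagonal entries $\sqrt{2bn}$. Its eigenvalues are $\pm E_n$, with $E_n=\sqrt{k^2+2bn}$. For $f\in\mathcal{C}_c(\R)$ we obtain
\[ \int f\,\dd\cJ=\frac{b}{2\pi}\int_\R\Big(f(k)+\sum_{n\geq1}\frac{k}{E_n}\big(f(E_n)-f(-E_n)\big)\Big)\frac{\dd k}{2\pi}~. \]
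The sum is finite and odd in $k$, so it integrates to zero. For $|E|<\sqrt{2b}$ only $L_0\oplus0$ contributes, and $\sigma_3=1$ there.
\end{proof}

\subsection{Moderate disorder}
The following perturbative statement is what the analogue of \cite[proposition 3.1]{Tsai} gives directly. It is a routine use of Mourre's method and is not needed later.

\begin{prop}\label{prop_window}
For any bounded Hermitian potential $W$, the spectrum of $H=H_0+W$ is purely absolutely continuous on $|E|<\sqrt b-\|W\|_\infty$.
\end{prop}

\begin{proof}
For a spinor $\psi=(\alpha,\beta)$, \eqref{eqn_model} gives $\|H_0\psi\|^2\geq\|\fd^*\beta\|^2\geq2b\|\beta\|^2$. If $\psi\in\ran\one_{[-\lambda,\lambda]}(H)$, it follows that
\[ \langle\psi,\sigma_3\psi\rangle=\|\psi\|^2-2\|\beta\|^2\geq\Big(1-\frac{(\lambda+\|W\|_\infty)^2}{b}\Big)\|\psi\|^2~. \]
The group $e^{i\kappa x_3}$ preserves the domain of $H$. The commutator $i[H,x_3]=\sigma_3$ is bounded and commutes with $x_3$. By Mourre's theorem \cite{Mourre}, there is no singular spectrum where this commutator is strictly positive.
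\end{proof}

Taking $W=-\sigma\cdot a$ and squaring, the Pauli operator of $(0,0,b)+\curl a$ is purely absolutely continuous below $(\sqrt b-\|a\|_\infty)^2$, provided $\|a\|_\infty<\sqrt b$.

%%%%%%%%
\section{The current of a random field}\label{sec_current}
For strong disorder the modes no longer move one way, but the net count is unchanged.

\begin{thm}\label{thm_current}
For an admissible pair with $\E B=(0,0,b)$ and $b>0$, the current is $\frac{b}{4\pi^2}\dd E$.
\end{thm}

We first remove bounded potentials.

\begin{lem}\label{lem_inv}
If $(B,W)$ and $(B,Y)$ are admissible and $Y$ is bounded, then $(B,W)$ and $(B,W+Y)$ have the same current.
\end{lem}

\begin{proof}
Take non-real numbers $z_1,\dots,z_5$, and set $f(E)=\prod_j(E-z_j)^{-1}$ and $R_j=(H-z_j)^{-1}$. By lemma \ref{lem_trace}, $\|R_j\|_4<\infty$ with respect to $\tau_3$. The resolvent identity shows that $s\mapsto(H+sY-z_j)^{-1}$ is differentiable at $s=0$, both in operator norm and in $\|\cdot\|_4$. Its derivative is $-R_jYR_j$. By H\"older's inequality, for any bounded stationary Hermitian potential $X$,
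\[ \Phi(X,Y):=\frac{\dd}{\dd s}\Big|_{s=0}\tau_3\big(Xf(H+sY)\big)=-\sum_{j=1}^5\tau_3(XR_1\cdots R_jYR_j\cdots R_5)~. \]
The $R_j$ commute. Using cyclicity and reversing their order, we get $\Phi(X,Y)=\Phi(Y,X)$.

Now $H+s\sigma_3=e^{-isx_3}He^{isx_3}$, and $e^{isx_3}$ commutes with $Y$ and $\one_\Lambda$. Therefore $\tau_3(Yf(H+s\sigma_3))$ does not depend on $s$, and
\[ \Phi(\sigma_3,Y)=\Phi(Y,\sigma_3)=0~. \]
The same holds with $H+s_0Y$ in place of $H$. Hence $\tau_3(\sigma_3f(H+sY))$ is constant in $s$.

Choose $z_1=z_2=i$ and $z_3=z_4=-i$, and let $z_5$ vary. The finite measures $(E^2+1)^{-2}\dd\cJ(E)$ of the two pairs then have the same Stieltjes transform, so they coincide.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_current}]
\emph{Step 1: the current does not depend on $W$.} Put $W_n=W\min\{1,n/|W|\}$. By lemma \ref{lem_inv}, $(B,W_n)$ has the current of $(B,0)$. On each compact set $W_n=W$ for large $n$, and $M_n\leq M$. By corollary \ref{cor_cont}, $(B,W)$ has that current too.

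\emph{Step 2: averaging the field.} Let $\BB_L$ be the ball of radius $L$ about the origin, and define
\begin{align*}
B_L(x)&=\frac1{|\BB_L|}\int_{\BB_L}B(x+y)\,\dd y~,\\
a_L(x)&=-\frac1{|\BB_L|}\int_{\BB_L}\int_0^1B(x+sy)\times y\,\dd s\,\dd y~.
\end{align*}
Since $\dv B=0$, we have $\curl(B\times y)=(y\cdot\nabla)B$ for constant $y$. Consequently $\curl a_L=B-B_L$. The pair $(B_L,-\sigma\cdot a_L)$ is admissible, and its operator is conjugate to that of $(B,0)$ by multiplication with a phase function. Such a conjugation does not change $\tr(\sigma_3\one_\Lambda f(H)\one_\Lambda)$. By step 1, $(B,0)$ and $(B_L,0)$ have the same current.

\emph{Step 3: the limit $L\to\infty$.} By the mean ergodic theorem, $B_L(0)\to\E B$ in $L^4(\Omega)$. For $|x|\leq\rho\leq L$,
\[ |B_L(x)-B_L(0)|\leq\frac1{|\BB_L|}\int_{L-\rho\leq|y|\leq L+\rho}|B(y)|\,\dd y~, \]
and the right side has $L^4(\Omega)$ norm at most $c\rho/L$. Thus $\sup_{\BB_\rho}|B_L-\E B|\to0$ in $L^4(\Omega)$ for every $\rho$. Along a subsequence, corollary \ref{cor_cont} applies. The current of $(B,0)$ is therefore that of the constant field, which proposition \ref{prop_model} computes.
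\end{proof}

%%%%%%%%
\section{Lower bound of the absolutely continuous spectrum}\label{sec_lower}

\begin{thm}\label{thm_sing}
For every admissible pair, $\cJ^{\sg}=0$.
\end{thm}

The proof rests on the fact that a singular measure is concentrated on few windows. Fix $\eta>0$, and cut $\R$ into the windows $I=[j\delta,(j+1)\delta)$, $j\in\Z$. Call $I$ \emph{heavy} for a measure $\mu$ if $\mu(I)\geq\delta/\eta$, and \emph{light} otherwise. Let $\epsilon_\delta(\mu)$ be the total mass of the light windows.

\begin{lem}\label{lem_heavy}
A singular measure $\mu$ of mass at most $1$ has at most $\eta/\delta$ heavy windows, and $\epsilon_\delta(\mu)\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
The first claim follows from the bound on the mass. Given $\epsilon>0$, choose a compact set $Z$ with $|Z|=0$ and $\mu(\R\setminus Z)<\epsilon$. The windows that miss $Z$ have total mass less than $\epsilon$. The light windows that meet $Z$ have total mass at most $\eta^{-1}$ times the Lebesgue measure of the closed $\delta$-neighborhood of $Z$. This tends to zero.
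\end{proof}

\begin{proof}[Proof of theorem \ref{thm_sing}]
Fix a bounded Borel set $S$, and put $\Pi=\one_S(H)P^{\sg}$. Choose an orthonormal basis $e_1,e_2,\dots$ of $L^2(\Lambda;\C^2)$. The measures
\[ \mu_{m,\omega}(I)=\|\one_I(H_\omega)\Pi_\omega e_m\|^2 \]
are singular and have mass at most $1$. By lemma \ref{lem_trace},
\begin{equation}\label{eqn_sum}
\sum_m\E\|\Pi e_m\|^2\leq\cN(S)<\infty~.
\end{equation}
Fix an integer $\ell$ and numbers $\eta,\delta>0$. Only the finitely many windows that meet $S$ will matter.

\emph{Step 1: selecting vectors.} For $\gamma\in\Z^2$, the vector $U^*_{\gamma,\omega}e_m$ is supported in $\Lambda+\gamma$. These vectors are orthonormal. For each window $I$, let $Q_{I,\omega}$ project onto the closed span of
\[ \big\{U^*_{\gamma,\omega}e_m~:~m\leq\ell,\ \gamma\in\Z^2,\ I\text{ is heavy for }\mu_{m,T_\gamma\omega}\big\}~. \]
The composition rule for the $U_{\gamma,\omega}$ shows that $Q_I\in\cM_2$. Only $\gamma=0$ contributes to its trace, so
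\[ \tau_2(Q_I)=\sum_{m\leq\ell}\PP(I\text{ is heavy for }\mu_m)~. \]
By lemma \ref{lem_heavy}, $\sum_I\tau_2(Q_I)\leq\ell\eta/\delta$.

\emph{Step 2: their current is small.} Let $K_I\in\cM_2$ project onto the closure of $\ran(\one_I(H)\Pi Q_I)$. Since $K_I\leq\one_I(H)\Pi$, the sum $K=\sum_IK_I$ is a projection and $K\leq\Pi$. By \eqref{eqn_dim}, $\tau_2(K_I)\leq\tau_2(Q_I)$. Applying proposition \ref{prop_window_current} in each window gives
\begin{equation}\label{eqn_K}
\big|\E\tr(\sigma_3\one_\Lambda K\one_\Lambda)\big|\leq\frac\delta2\sum_I\tau_2(Q_I)\leq\frac{\ell\eta}2~.
\end{equation}

\emph{Step 3: the remainder is small.} Let $m\leq\ell$. The range of $K$ contains $\one_I(H)\Pi e_m$ for every window $I$ that is heavy for $\mu_m$. Now $\|(\Pi-K)e_m\|$ is the distance from $\Pi e_m$ to this range. Hence $\|(\Pi-K)e_m\|^2\leq\epsilon_\delta(\mu_m)$. As $\Pi-K$ is a projection below $\Pi$,
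\[ \big|\tr\big(\sigma_3\one_\Lambda(\Pi-K)\one_\Lambda\big)\big|\leq\sum_m\|(\Pi-K)e_m\|^2\leq\sum_{m\leq\ell}\epsilon_\delta(\mu_m)+\sum_{m>\ell}\|\Pi e_m\|^2~. \]
Together with \eqref{eqn_K}, this yields
\[ |\cJ^{\sg}(S)|\leq\frac{\ell\eta}2+\sum_{m\leq\ell}\E\,\epsilon_\delta(\mu_m)+\sum_{m>\ell}\E\|\Pi e_m\|^2~. \]
Let $\delta\to0$. The middle term disappears by lemma \ref{lem_heavy} and dominated convergence. Then let $\eta\to0$, and finally let $\ell\to\infty$, using \eqref{eqn_sum}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_main} (1) and (2)]
Theorems \ref{thm_current} and \ref{thm_sing} give $\cJ^{\ac}=\cJ=\frac{b}{4\pi^2}\dd E$. This proves (1).

Let $n(\omega,E)$ be a jointly measurable density of the absolutely continuous measure $S\mapsto\tr(\one_\Lambda\one_S(H_\omega)P^{\ac}_\omega\one_\Lambda)$. By (1), $\E\,n(\cdot,E)\geq b/4\pi^2$ for almost every $E$. For such an $E$, the event
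\[ \{\omega~:~n(T_y\omega,E)>0\text{ for some }y\in\mathbb{Q}^3\} \]
has positive probability and is invariant under $\mathbb{Q}^3$. The action on $L^2(\Omega)$ is strongly continuous, so the event is invariant under $\R^3$ up to null sets. By ergodicity it has probability one.

By Fubini's theorem, almost every $\omega$ lies in this event for almost every $E$. Take such an $\omega$ and a Borel set $S$ with $|S|>0$. Then $\int_Sn(T_y\omega,E)\,\dd E>0$ for some $y$. Since $H_{T_y\omega}$ is unitarily equivalent to $H_\omega$, we conclude that $\one_S(H_\omega)P_\omega^{\ac}\neq0$.
\end{proof}

%%%%%%%%
\section{Absence of the singular spectrum}\label{sec_pure}
It remains to prove theorem \ref{thm_main} (3). The strategy is to show that a bound state created by a local perturbation couples to an extended state of the same energy, and is destroyed by a further local change.

We work on the Polish space of pairs $\xi=(B,W)$ of continuous fields with $\dv B=0$. We write $\PP$ for the law of $\xi$, and $\xi+w$ for $(B,W+w)$. Three standard results are needed.
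\begin{itemize}
\item \emph{Boundary values} \cite[section 6.1]{Yafaev}. If $X$ is Hilbert--Schmidt and $H$ is self-adjoint, then $X(H-E-i\epsilon)^{-1}X^*$ converges in $\fS_2$ as $\epsilon\downarrow0$, for almost every $E$.
\item \emph{Spectral averaging} \cite[section 4]{CH}. If $u\geq0$ is bounded and $N\subset\R$ is a Borel null set, then $\one_N(H+su)u=0$ for almost every $s\in\R$.
\item \emph{Unique continuation} \cite{Jerison}. An $H^1_{\rm loc}$ solution of $D\psi=V\psi$ on a ball, with $V$ bounded, vanishes identically if it vanishes on a non-empty open set.
\end{itemize}

\begin{proof}[Proof of theorem \ref{thm_main} (3)]
There are five steps.

\subsection*{Step 1}
We set up the boundary values. For an integer $\rho\geq1$, let
\[ G_\xi(z)=\one_{\BB_\rho}(H_\xi-z)^{-1}\one_{\BB_\rho}~, \]
acting on $L^2(\BB_\rho;\C^2)$. The proof of lemma \ref{lem_trace} works on any ball. It shows that $G_\xi(z)$ is compact, and that $\one_{\BB_\rho}\one_I(H_\xi)$ is Hilbert--Schmidt for bounded intervals $I$. The contribution of $\R\setminus I$ to $G_\xi(z)$ is analytic across the interior of $I$. Hence the norm limit $G_\xi=G_\xi(E+i0)$ exists for almost every $E$ and all $\rho$. Call such an $E$ \emph{regular} for $\xi$. The limit is compact and $\im G_\xi\geq0$.

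Let $\mathcal{G}$ be the set of $(\xi,E)$ such that $E$ is regular for $\xi$ and $\im G_\xi\neq0$ for some $\rho$, and hence for all larger $\rho$. The operator $\pi^{-1}\im G_\xi$ is the density of the absolutely continuous part of the spectral measure of $H_\xi$, compressed to $\BB_\rho$. By (2), $\mathcal{G}$ has full measure for $\PP\otimes\dd E$.

Let $E$ be regular for $\xi$, and let $w\in\mathcal{C}^\infty_c(\BB_\rho;\Herm)$. The number
\[ d_\xi(E,w)=\dim\ker(1+G_\xi w) \]
does not depend on $\rho$. The resolvent identity reads $(1+G_\xi(z)w)G_{\xi+w}(z)=G_\xi(z)$. It has two consequences. First, if $d_\xi(E,w)=0$, then $E$ is regular for $\xi+w$. Second, if $E$ is regular for both $\xi$ and $\xi+w'$, then
\[ (1+G_\xi w')(1+G_{\xi+w'}w)=1+G_\xi(w'+w)~. \]
Setting $w=-w'$ shows that the first factor is onto, and thus invertible. Therefore
\begin{equation}\label{eqn_shift}
d_{\xi+w'}(E,w)=d_\xi(E,w'+w)~.
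\end{equation}

Fix a non-negative function $u\in\mathcal{C}^\infty_c(\R^3)$. Steps 2 to 4 prove the following \emph{claim}: for almost every $(\xi,E)\in\mathcal{G}$, we have $d_\xi(E,su)=0$ for all real $s$.

\subsection*{Step 2}
We derive an orthogonality relation. Suppose that $(\xi,E)\in\mathcal{G}$ and $d_\xi(E,s_0u)=k\geq1$. In particular $s_0\neq0$. Choose $\rho$ so that $\BB_\rho$ contains the support of $u$ in its interior and $G=G_\xi$ has $\im G\neq0$.

Let $\psi'\in\ker(1+Gw')$ for some Hermitian $w'$. Then $\langle w'\psi',Gw'\psi'\rangle=-\langle w'\psi',\psi'\rangle$ is real. Since $\im G\geq0$, this forces
\begin{equation}\label{eqn_nonrad}
(\im G)\,w'\psi'=0~,\qquad\text{and so}\qquad G^*w'\psi'=-\psi'~.
\end{equation}
Put
\[ \mathcal{K}=\ker(1+s_0Gu)~,\qquad \mathcal{S}=\{\varphi~:~(1+s_0Gu)\varphi\in\ran\im G\}\supset\mathcal{K}~. \]
For $\varphi\in\mathcal{S}$, the two identities in \eqref{eqn_nonrad} give
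\begin{equation}\label{eqn_orth}
0=\langle w'\psi',(1+s_0Gu)\varphi\rangle=\langle(w'-s_0u)\psi',\varphi\rangle~.
\end{equation}

The space $\mathcal{S}$ is strictly larger than $\mathcal{K}$. Indeed, by \eqref{eqn_nonrad}, $u\mathcal{K}$ lies in the kernel of the adjoint $1+s_0uG^*$. Multiplication by $u$ is injective on $\mathcal{K}$, and both kernels have dimension $k$, so $u\mathcal{K}$ is that whole kernel. By \eqref{eqn_nonrad} again, $u\mathcal{K}$ is orthogonal to $\ran\im G$. Hence the non-zero space $\ran\im G$ lies in the range of $1+s_0Gu$.

Both $G$ and $G^*$ are right inverses of $H_\xi-E$ in the sense of distributions on the ball. Thus every $\varphi\in\mathcal{S}$ solves $(H_\xi+s_0u-E)\varphi=0$ there. It is continuous by elliptic regularity. If $\varphi\neq0$, unique continuation shows that it is non-zero on a dense open set.

\subsection*{Step 3}
We find a direction that destroys the bound state. Fix once and for all a countable set $\mathcal{W}\subset\mathcal{C}_c^\infty(\R^3;\Herm)$ that contains a uniformly dense subset of $\mathcal{C}_c^\infty(\BB_\rho;\Herm)$ for each $\rho$.

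Choose a non-zero $\psi\in\mathcal{K}$. Since $\psi=-s_0Gu\psi$, we have $\langle u\psi,\psi\rangle>0$. After subtracting a multiple of $\psi$ from an element of $\mathcal{S}\setminus\mathcal{K}$, we obtain a non-zero $\varphi\in\mathcal{S}$ with $\langle u\psi,\varphi\rangle=0$. There is a point at which neither $\psi$ nor $\varphi$ vanishes, and the Hermitian matrices span all matrices over $\C$. Hence some $w\in\mathcal{W}$ supported in $\BB_\rho$ has
\begin{equation}\label{eqn_couple}
\langle w\psi,\varphi\rangle\neq0~.
\end{equation}
As $Gu$ is compact, there is a closed interval $I$ with rational endpoints in which $s_0$ is the only $s$ with $d_\xi(E,su)>0$. We assert that
\begin{equation}\label{eqn_iso}
d_\xi(E,tw+su)\neq k\quad\text{for all }s\in I\text{ and all sufficiently small }t\neq0~.
\end{equation}

Suppose instead that $d_\xi(E,t_nw+s_nu)=k$, with $s_n\in I$ and $0\neq t_n\to0$. Invertibility is an open condition, so $s_n\to s_0$. The kernels have constant dimension, so they converge to $\mathcal{K}$. Pick $\psi_n$ in these kernels with $\psi_n\to\psi$. Apply \eqref{eqn_orth} with $w'=t_nw+s_nu$ and $\psi'=\psi_n$, once against $\psi$ and once against $\varphi$:
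\begin{align*}
t_n\langle w\psi_n,\psi\rangle+(s_n-s_0)\langle u\psi_n,\psi\rangle&=0~,\\
t_n\langle w\psi_n,\varphi\rangle+(s_n-s_0)\langle u\psi_n,\varphi\rangle&=0~.
\end{align*}
The first equation gives $|s_n-s_0|\leq c|t_n|$. Divide the second by $t_n$ and let $n\to\infty$. The result is $\langle w\psi,\varphi\rangle=0$, contrary to \eqref{eqn_couple}.

\subsection*{Step 4}
We prove the claim. For $k\geq1$ and a closed rational interval $I$, let
\[ Z_{k,I}=\{(\xi,E)\in\mathcal{G}~:~d_\xi(E,su)=k\text{ for some }s\in I\}~. \]
For $w\in\mathcal{W}$, let $Z_{k,I,w}$ consist of those $(\xi,E)\in Z_{k,I}$ such that $(\xi+tw,E)\notin Z_{k,I}$ for all sufficiently small $t\neq0$. These sets belong to the $\sigma$-algebra generated by the analytic sets, so they are universally measurable. By \eqref{eqn_iso} and \eqref{eqn_shift}, every point of $\mathcal{G}$ that violates the claim lies in one of the countably many sets $Z_{k,I,w}$.

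For any $(\xi,E)$, the set of $t$ with $(\xi+tw,E)\in Z_{k,I,w}$ consists of isolated points, and is therefore countable. By Fubini's theorem there is a $t$ for which
\[ \{(\xi,E)~:~(\xi+tw,E)\in Z_{k,I,w}\} \]
is null for $\PP\otimes\dd E$. By quasi-invariance, $Z_{k,I,w}$ is null. This proves the claim.

\subsection*{Step 5}
By the claim and step 1, almost every $\xi$ has a Borel null set $N_\xi\subset\R$ such that every $E\notin N_\xi$ is regular for $\xi+su$, for all real $s$. The singular part of a measure is carried by the points where its Stieltjes transform has no finite boundary value. Applying this to compactly supported vectors gives
\[ P^{\sg}(H_\xi+su)\leq\one_{N_\xi}(H_\xi+su)\qquad\text{for all }s~. \]
By spectral averaging, $P^{\sg}(H_\xi+su)\,u=0$ for almost every $s$. Fubini's theorem provides one $s$ for which this holds for almost every $\xi$. By quasi-invariance, $P^{\sg}(H_\xi)\,u=0$ almost surely. Let $u$ run through a sequence of functions that are positive on larger and larger balls. Then $P^{\sg}=0$ almost surely.
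\end{proof}

%%%%%%%%
\end{document}
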